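# The restricted isometry threshold for random convolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, how many rows a partial random circulant matrix needs in order to have the restricted isometry property of order $s$, for the worst fixed set of rows. The answer is $s\log n+s\log s\log\log s$. The best previous upper bound was $s\log^2s\log^2n$. Our upper bound holds for convolution on every finite group. Our lower bound holds for consecutive rows of an ordinary circulant matrix, and shows that the rate $s\log(en/s)$ of matrices with independent entries is not attained. For orbits of arbitrary unitary representations, and for Gabor matrices, we reduce the number of logarithmic factors from four to two.

## 1. Introduction

The restricted isometry constant $\delta_s$ of $\Phi\in\mathbb C^{m\times n}$ is the supremum of $|\|\Phi v\|_2^2-1|$ over $s$-sparse unit vectors $v$. If $\delta_{2s}\le1/2$, then $\ell_1$-minimization stably recovers all $s$-sparse vectors [FR, Theorem 6.12]. Any matrix with this property has $m\ge cs\log(en/s)$ rows [FR, Corollary 10.8].

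Throughout, $\xi$ has independent real or complex entries of mean zero and variance one, with $\mathbb P(|\xi_v|>u)\le2e^{-u^2/(2\tau^2)}$. The letters $C,c$ denote positive constants depending at most on $\tau$.

A partial random circulant matrix consists of $m$ rows, indexed by a set $\Omega$, of $m^{-1/2}(\xi_{i-j})_{i,j\in\mathbb Z_n}$. More generally, Gilles and Führ [GF] consider the rows $m^{-1/2}(\pi(g)\xi)^*$, $g\in\Omega$, where $\pi$ is a unitary, possibly projective, representation of a finite group.

### Previous results

We list sufficient orders of $m$ at fixed distortion.

- For arbitrary fixed $\Omega$, Rauhut, Romberg and Tropp [RRT] obtained $(s\log n)^{3/2}$. Krahmer, Mendelson and Rauhut [KMR] obtained $s\log^2s\log^2n$, which to my knowledge has remained the best bound. They also obtained $s\log^2s\log^2m$ for Gabor matrices.
- Gilles and Führ extended this to orbits, with the bound $\mu s\log^2(\mu s)\log^2n$. Here $\mu=\max_j\sup_{\|y\|_2=1}\sum_{g\in\Omega}|(\pi(g)y)_j|^2$, which equals $1$ for regular representations.
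- For *random* $\Omega$ and bounded $\xi$, Huang, Pang and Xu [HPX] obtained $s\log^2s\log n$.
- For random $\Omega$, Mendelson, Rauhut and Ward [MRW] proved recovery, though not restricted isometry, with $s\log(en/s)$ rows when $s\lesssim\sqrt{n/\log n}$. For $s=n^a$ with $1/2<a<1$, their bound is $s\log^3n\log\log n$.
- For the different model of randomly sampled rows of a Fourier or Hadamard matrix, Burstein, Iosevich and Krause [BIK] recently obtained $s\log(2s)\log(2en/s)$.

### New results

Call $\Phi$ a **Latin ensemble** if
$$\Phi_{ij}=m^{-1/2}c_{ij}\,\xi_{\sigma(i,j)},$$
where the $c_{ij}$ are fixed scalars of modulus one, and the fixed array $\sigma$ repeats no symbol in any row or column. For every finite group and every $\Omega$, the regular representation gives a Latin ensemble, with $\sigma(g,j)=g^{-1}j$ and generator $\bar\xi$. Partial circulant, Toeplitz and Hankel matrices are all Latin ensembles.

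**Theorem 1.** Let $\Phi$ be an $m\times n$ Latin ensemble, $1\le s\le n$ and $\delta,\eta\in(0,1)$. If
$$m\ge C\delta^{-2}s\,\big[\log(2n/\eta)+\log(2m)\log(2+m/s)\big],$$
then $\delta_s\le\delta$ with probability at least $1-\eta$.

**Theorem 2.** Let $\Phi_{ij}=m^{-1/2}\xi_{i-j}$ for $0\le i<m$ and $j\in\mathbb Z_n$, where $3\le m\le n$ and $\xi$ is real Gaussian or Rademacher. With probability at least $1-Cm^{-c}$, we have $\delta_s>1$ whenever $Cm/(\log m\log\log m)\le s\le n$.

These theorems identify the threshold. For $2\le s\le n$, put
$$m_*=s\log n+s\log s\,\log\log(3s).$$

- If $m\ge Cm_*$, then for every group of order $n$ and every fixed $\Omega$ of size $m$, we have $\delta_s\le1/2$ with probability at least $1-1/n$. Indeed, with $u=m/s$, the inequality $u\ge C\log s\log(2+u)$ holds once $u\ge C'\log s\log\log(3s)$.
- If $m\le cm_*$, the matrix of Theorem 2 has $\delta_s>1/2$ with probability at least $1-Cm^{-c}$. This follows from Theorem 2 and the universal bound $m\ge cs\log(en/s)$.

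In particular, the rate of independent entries is attained for every $\Omega$ when $\log s\lesssim\log n/\log\log n$. For $s=n^a$ with $0<a<1$, the worst-case order is $s\log n\log\log n$.

Part of the proof needs no combinatorial structure.

**Theorem 3.** Let $B_1,\dots,B_n\in\mathbb C^{m\times N}$ satisfy $\operatorname{tr}(B_j^*B_l)=m\mathbf 1_{j=l}$ and $\|B_j\|^2\le\mu$. Let $\Phi$ have columns $m^{-1/2}B_j\xi$. If
$$m\ge C\delta^{-2}\mu s\,\big[\log(2m)\log(en/s)+\log(1/\eta)\big],$$
then $\delta_s\le\delta$ with probability at least $1-\eta$.

Let the rows of $B_j$ be the $j$th rows of the matrices $\pi(g)$, $g\in\Omega$. Up to complex conjugation, this gives the orbit matrix of any representation, with the same $\mu$ as in [GF]. Taking the $B_j$ to be the $m^2$ time-frequency shifts gives the bound $m\gtrsim s\log^2m$ for Gabor matrices.

I do not claim that Theorem 3 is sharp for every representation. Theorem 2 concerns restricted isometry for consecutive rows. It does not rule out better bounds for other sets $\Omega$, or for recovery alone.

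### Method

We split a vector into a part concentrated on a few structured sets and parts that are increasingly spread out.

For the concentrated part, one entropy potential pays for approximation at all scales (Section 4). This principle appears in [BIK], and is related to Talagrand's ellipsoid theorem [Ta] and van Handel's interpolation method [vH].

The main new step concerns the spread parts (Section 5). Their Gram matrices have much smaller metric entropy than the bound available for the convolution operators themselves. This allows one Gaussian comparison, in the manner of Chevet's inequality, to handle many scales at once.

## 2. Reduction to a Gaussian estimate

Unmarked norms are Euclidean or operator norms. Let $m,n\ge2$ and $1\le s\le n$. For $A_1,\dots,A_n\in\mathbb R^{m\times N}$, write $A_z=\sum_jz_jA_j$. Assume that
$$\|A_j\|\le1,\qquad \|A_z\|_F^2\le st\|z\|_2^2\quad(z\in\mathbb R^n).\tag{1}$$
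Let $g,g'$ be independent standard Gaussian vectors, and put
$$T=\{x\in[0,\infty)^n:\|x\|_1\le1,\ \|x\|_2^2\le1/s\},\qquad Q(x,z)=\langle A_xg',A_zg\rangle,$$
$$Z=\sup_{x\in T}|Q(x,x)|,\qquad R_0(g)=\sup_{x\in T}\|A_xg\|,\qquad R=\max(R_0(g),R_0(g')).$$
Write $x|_U=x\mathbf 1_U$ and $x(U)=\sum_{j\in U}x_j$. Call $x\in T$ **$\rho$-spread** if
$$\Big\|\sum_lx_lA_l^TA_l\Big\|\le\rho,\qquad \max_j\Big\|\sum_lx_lA_lA_j^TA_jA_l^T\Big\|\le\rho.\tag{2}$$
Decreasing coordinates preserves this property. By Cauchy–Schwarz, it implies
$$\|A_x\|^2\le\rho\|x\|_1.\tag{3}$$

The Latin structure enters only through the following hypothesis.

**(H)** There is a family $\mathcal W$ of at most $mn$ subsets of $[n]$, each of size at most $st$, such that $x\in T$ is $\rho$-spread whenever $x(W)\le\rho$ for all $W\in\mathcal W$.

**Proposition 4.** Suppose that either

- (a) $L=\log m\log(en/s)$, or
- (b) (H) holds and $L=\log n+\log m\log t$.

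If $t\ge C_0\max(L,1)$ for a large absolute constant $C_0$, then $Z\le C(R+\sqrt t)\sqrt L$ with probability at least $0.9$.

### Proof of Theorems 1 and 3 from Proposition 4

*Moments of $Z$.* Put $\bar R=\mathbb ER_0(g)$. The function $R_0$ is $1$-Lipschitz, $Z$ is $R_0(g')$-Lipschitz in $g$, and $\mathbb E_gZ$ is $\bar R$-Lipschitz in $g'$. Gaussian concentration gives
$$\|Z-\mathbb EZ\|_{L_p}\le C(\sqrt p\,\bar R+p)\qquad(p\ge1).$$
With Markov's inequality and Proposition 4, this yields $\mathbb EZ\le C(\bar R+\sqrt t)\sqrt L$.

Jensen's inequality and the identity $\|Ag\|^2-\|Ag'\|^2=\langle A(g+g'),A(g-g')\rangle$ give $\bar R^2\le t+2\mathbb EZ$. Hence $\bar R\le C\sqrt t$, and
$$\|Z\|_{L_p}\le C\big(\sqrt{t(L+p)}+p\big).\tag{4}$$

*Choice of matrices.* A Latin ensemble has the form in Theorem 3 with $\mu=1$: let $B_j$ have entry $c_{ij}$ at $(i,\sigma(i,j))$ and zeros elsewhere.

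For either theorem, let $A_{j,a}$ be $\mathrm i^aB_j/\sqrt\mu$, $0\le a\le3$, regarded as a real $2m\times2N$ matrix. These $4n$ matrices satisfy (1) with $t=4m/(\mu s)$. We apply Proposition 4 with dimensions $2m$ and $4n$.

If $v$ is an $s$-sparse unit vector, the positive and negative parts of the real and imaginary parts of $v/\sqrt{2s}$ form a vector $x\in T$. Writing $B_x$ for the complex matrix corresponding to $A_x$, we get
$$\delta_s\le\frac8t\sup_{x\in T}\big|\|B_x\xi\|^2-\|B_x\|_F^2\big|.\tag{5}$$

*Verification of (H) for Latin ensembles.* The matrix $B_l^*B_l$ is the diagonal indicator of the symbols in column $l$. The matrix $B_lB_j^*B_jB_l^*$ is the diagonal indicator of those rows $i$ for which $\sigma(i,l)$ occurs in column $j$. So both sums in (2) are diagonal, with entries $x(W)$, where $W$ is one of the sets
$$\{(l,a):\text{a given symbol occurs in column }l\},\qquad\{(l,a):\sigma(i,l)\text{ occurs in column }j\}.$$
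There are at most $2mn$ such sets. Each has size at most $4m=st$, because no row repeats a symbol.

*Gaussian comparison.* As in [KMR], the $L_p$ norm of the supremum in (5) is at most $C\|Z\|_{L_p}$. We recall the argument.

Decoupling [KMR, Theorem 2.4] replaces the off-diagonal part of $\|B_x\xi\|^2$ by $4\operatorname{Re}\langle B_x\xi',B_x\xi\rangle$, where $\xi'$ is an independent copy. Split both vectors into real and imaginary parts. Symmetrization and the contraction principle under tail domination [LT, Lemma 4.6] replace these parts by Gaussian vectors, at the cost of a constant. The same two tools replace the diagonal part $\sum_v(B_x^*B_x)_{vv}(|\xi_v|^2-1)$ by $\sum_v(B_x^*B_x)_{vv}g_vg'_v$.

Each of the five resulting processes is a conditional expectation of $Q(x,x)$. For the last one, condition on the products $g_vg'_v$. Jensen's inequality proves the claim.

Now (4), (5) and Markov's inequality with $p=\max(1,\log(1/\eta))$ prove both theorems. ∎

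## 3. Tools

It suffices to prove Proposition 4 with the supremum in $Z$ restricted to an arbitrary finite set $T_0\subset T$. The definition of $R$ is unchanged.

**Matrix inequalities.** For independent centered random matrices $Y_i$ with $d$ rows,
$$\mathbb E\Big\|\sum_iY_i\Big\|^2\le C\log(2d)\sum_i\mathbb E\|Y_i\|^2.\tag{6}$$
This follows from the type 2 constant $C\sqrt p$ of the Schatten class $S_p$ [TJ].

We also use the matrix Bernstein inequality [Tr]. Suppose that a random $m\times m$ matrix satisfies $\|Y\|\le1$ and $\|\mathbb EYY^T\|,\|\mathbb EY^TY\|\le\rho$. Then the average of $M$ independent copies is within $C(\sqrt{\rho u/M}+u/M)$ of $\mathbb EY$, with probability at least $1-2me^{-u}$.

**Widths.** For $X\subset\mathbb R^n$, let $\omega(X)$ be the supremum of $\mathbb E\sup_{x\in X}|\langle x,\gamma\rangle|$ over all centered Gaussian vectors with $\mathbb E\gamma_j^2\le1$. Arbitrary correlations are allowed. If $\|x\|_1\le w$ on $X$, then
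$$\omega(X)\le Cw\sqrt{\log n}.\tag{7}$$
Suppose also that $\|x\|_2^2\le1/s$ on $X$, and that all supports lie in one set $U$ with $|U|\le se^D$, where $D\ge1$. Then
$$\omega(X)\le C(w\sqrt D+e^{-D}).\tag{8}$$
To see this, take expectations, with $a=\sqrt{6D}$, in
$$|\langle x,\gamma\rangle|\le aw+s^{-1/2}\Big(\sum_{j\in U}(|\gamma_j|-a)_+^2\Big)^{1/2}.$$

**Lemma 5.** Let $P$ be an orthogonal projection of rank $r$, and suppose that $\|A_z\|\le\alpha$ on $X$. With probability at least $1-e^{-u^2}$,
$$\sup_{z\in X}\|PA_zg\|\le2\omega(X)+C\alpha(\sqrt r+u).$$

*Proof.* For a unit vector $v$, the function $\sup_{z\in X}\langle v,A_zg\rangle$ is $\alpha$-Lipschitz and has mean at most $\omega(X)$. Apply Gaussian concentration on a $1/2$-net of the unit sphere in the range of $P$. Such a net needs at most $5^r$ points. ∎

**Costs.** A function $\phi$ on $T_0$ has *cost* $\ell(x)$ if there are nonnegative weights $\nu$ on its values, of total mass at most one, with $\nu(\phi(x))\ge e^{-\ell(x)}$. It has this cost *given* $\phi'$ if the same holds on each fibre of $\phi'$. Costs add when functions are specified successively.

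We use costs for union bounds. Suppose that an estimate attached to each value of $\phi$ fails with probability at most $e^{-u^2}$, and weakens as $u$ grows. Then, outside probability $e^{-u_0^2}$, it holds for every $x\in T_0$ with $u^2=u_0^2+\ell(x)$.

## 4. The concentrated part

Put $K=\lceil\log_2m\rceil$.

**Proposition 6.** Suppose that each $x\in T_0$ is assigned sets $\emptyset=U_0\subset U_1\subset\dots\subset U_K$ with $|U_K|\le se^D$, where $D\ge1$. Put $x^k=x|_{U_k\setminus U_{k-1}}$. Assume that
$$\|A_{x^k}\|\le2^{1-k}\|x^k\|_1^{1/2},$$
and that $U_k$ has cost $c_k(x)$ given the earlier sets, with $\sum_k4^{-k}c_k(x)\le\Gamma$. Put $L'=\Gamma+D\log m$. With probability at least $0.99$, every $x\in T_0$ satisfies
$$|Q(x|_{U_K},x|_{U_K})|\le C(R+\sqrt t+\sqrt{L'})\sqrt{L'}.$$

Taking $U_k=[n]$ for $k\ge1$, $\Gamma=0$ and $D=\log(en/s)$ proves Proposition 4(a).

*Proof.* **Step 1: the potential.** Let $\theta=e^{-D}/s$. Write $\operatorname{kl}(a,b)=a\log(a/b)-a+b$, the relative entropy between Poisson laws of means $a$ and $b$. On $T$, define
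$$\varphi(z)=\sum_j\operatorname{kl}(z_j+\theta,\theta)+Ds\|z\|_2^2.$$
This function is strictly convex and increases in each coordinate. By Jensen's inequality, its first term is at most
$$\sum_jz_j\log(1+z_j/\theta)\le\log(1+e^D).$$
Thus $0\le\varphi\le3D$. The Bregman divergence of $\varphi$ is
$$\Delta(z,p)=\sum_j\operatorname{kl}(z_j+\theta,p_j+\theta)+Ds\|z-p\|_2^2.$$
If $p$ minimizes $\varphi$ on a convex set containing $z$, first-order optimality gives
$$\Delta(z,p)\le\varphi(z)-\varphi(p).\tag{9}$$

**Step 2: a chain of approximations.** Set $U_k=U_K$ for $k>K$. Define increasing seminorms
$$\|z\|_{(k)}=\max_{i\le k}\|A_{z|_{U_i}}\|.$$
For $k\le K+4$ we will choose points $a_k$ with $\|a_k-x\|_{(k)}\le2^{-k-1}$. The *record at time $k$* is $(U_i,a_i)_{i\le k}$. It determines the convex set
$$\mathcal K_k=\{z\in T:\|z-a_i\|_{(i)}\le2^{-i}\text{ for }1\le i\le k\},$$
which contains $x$. Let $p_k$ minimize $\varphi$ on $\mathcal K_k$, so that $p_0=0$.

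Restriction to $U_k$ preserves $\mathcal K_k$, so $p_k$ is supported in $U_k$. The sets $\mathcal K_k$ decrease. By their definition and (9),
$$\|p_k-x\|_{(k)}\le\tfrac32\,2^{-k},\qquad\sum_k\|p_k-p_{k-1}\|_2^2\le3/s.\tag{10}$$

To choose $a_k$, fix the record at time $k-1$ and the set $U_k$. Put $M_k=C4^k\log m$. For $z\in T$ supported in $U_k$, let $\nu_z$ be the law of the vector supported in $U_k$ with independent coordinates
$$M_k^{-1}\operatorname{Poisson}\big(M_k(z_j+\theta)\big)-\theta.$$
Its mean is $z$, and its variances sum to at most $2/M_k$. Apply (6) to block diagonal matrices with $km$ rows. If the constant in $M_k$ is large enough, this vector is within $2^{-k-3}$ of $z$ in $\|\cdot\|_{(k)}$ with probability at least $1/2$.

Consider the $x\in T_0$ with the fixed data. Let $O_x$ be the closed $\|\cdot\|_{(k)}$-ball of radius $2^{-k-2}$ about $x$. List these balls in decreasing order of $\nu_{p_{k-1}}$-measure, and keep each ball that is disjoint from those already kept. Every $O_x$ meets a kept ball of at least the same measure. Let $a_k$ be its centre. Then $\|a_k-x\|_{(k)}\le2^{-k-1}$. Since the kept balls are disjoint, $a_k$ has cost $-\log\nu_{p_{k-1}}(O_x)$ given the fixed data.

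**Step 3: the cost of the chain.** Let $z_k$ minimize $\varphi$ on $\{z\in T:\|z-x\|_{(k)}\le2^{-k-3}\}$. It is supported in $U_k$, and $\nu_{z_k}(O_x)\ge1/2$. The relative entropy of $\nu_{z_k}$ with respect to $\nu_{p_{k-1}}$ is at most $M_k\Delta(z_k,p_{k-1})$. The data processing inequality for the event $O_x$ gives
$$-\log\nu_{p_{k-1}}(O_x)\le2M_k\Delta(z_k,p_{k-1})+2.$$

The triangle inequality shows that $z_k\in\mathcal K_{k-1}$. By (10), $p_{k+4}$ is a competitor in the definition of $z_k$. Therefore (9) gives
$$\sum_{k\le K}\Delta(z_k,p_{k-1})\le\sum_{k\le K}\big[\varphi(p_{k+4})-\varphi(p_{k-1})\big]\le15D.$$
The record at time $k$ has cost
$$\ell_k=\sum_{i\le k}\big[c_i+2M_i\Delta(z_i,p_{i-1})+2\big]\ge2k.$$
Summing geometric series gives $\sum_{k\le K}4^{-k}\ell_k\le CL'$. Hence the numbers $\lambda_k=\sqrt D+2^{-k}\sqrt{\ell_k}$ satisfy
$$\sum_{k\le K}\lambda_k^2\le CL'.\tag{11}$$

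**Step 4: the quadratic form.** Put $d_k=p_k-p_{k-1}$, $e_k=x|_{U_k}-p_k$, and $\widetilde Q(a,b)=Q(a,b)+Q(b,a)$. Then $d_k+e_k-e_{k-1}=x^k$. Telescoping $Q(p_k,p_k)+\widetilde Q(p_k,e_k)$ gives
$$Q(x|_{U_K},x|_{U_K})=\sum_{k=1}^K\Big[\widetilde Q(p_{k-1},x^k)+\widetilde Q(d_k,e_k+d_k/2)\Big]+Q(e_K,e_K).\tag{12}$$

Let $X_k$ consist of the vectors supported in $U_k$ with $\|z\|_1\le1$, $\|z\|_2^2\le1/s$ and $\|A_z\|\le2^{-k}$. By (8), $\omega(X_k)\le C\sqrt D$. By (10) and the hypothesis,
$$d_k,e_k\in CX_k,\qquad x^k\in2\sqrt{v_k}\,X_k,\qquad\text{where }v_k=\|x^k\|_1+s\|x^k\|_2^2.$$
Note that $\sum_kv_k\le2$.

With probability at least $0.99$, the following estimates hold for all $x\in T_0$ and $k\le K$, and also with $g,g'$ exchanged:
$$\sup_{z\in X_k}|\langle y,A_zg\rangle|\le C\lambda_k\|y\|\qquad\text{for }y\in\{A_{p_{k-1}}g',A_{d_k}g'\},$$
$$\|A_{d_k}g'\|\le\sqrt{st}\,\|d_k\|_2+C\lambda_k,\qquad\sup_{z\in X_K}\|A_zg\|\le C\lambda_K.$$
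The first is Lemma 5 in rank one, conditionally on $g'$. The second is Gaussian concentration and (1). The third is Lemma 5 with $P=I$. In each case we take the union bound over records with $u^2=\ell_k+k+C$.

Insert these estimates in (12), and use $\|A_{p_{k-1}}g'\|\le R$. By Cauchy–Schwarz, (10) and (11), the three kinds of terms contribute at most $CR\sqrt{L'}$, $C(\sqrt t+\sqrt{L'})\sqrt{L'}$ and $CL'$, respectively. ∎

## 5. Spread vectors

We now work under the assumptions of Proposition 4(b). Put $\Lambda=\log(mn)\le L$ and $G_z=A_zA_z^T$. In this section,
$$q\ge t\text{ is an integer},\qquad\rho=q^{-200},\qquad b\ge q^{200}\text{ is a power of }q.$$
By the choice of $C_0$, we may assume $C\Lambda\le q$ for each absolute constant below. The numerical exponents are chosen only to leave room.

**Lemma 7 (few Gram matrices).** Let $X\subset T$ be a finite set of $\rho$-spread vectors, and put $\varepsilon=q^{-30}/b$. There are a partition of $X$ into at most $\exp(bq^{-38})$ cells and a set $\mathcal S\subset\{G_z:z\in X-X\}$ of size at most $\exp(bq^{-38})$ with these properties.

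1. If $x,\bar x$ lie in the same cell, then $G_{x-\bar x}$ is within $\varepsilon$ of $\mathcal S$ in operator norm.
2. For each cell there are $x_0\in X$ and $z_0\in X-X$ such that $G_x\preceq2G_{x_0}+2G_{z_0}+2\varepsilon I$ throughout the cell.

*Proof.* We use Maurey's empirical method three times. Put $M=bq^{-40}$. Let $\mathcal E$ be the set of averages of $M$ vectors, each zero or a signed coordinate vector. Then $|\mathcal E|\le(2n+1)^M$.

For $\|z\|_1\le1$, let $\hat z\in\mathcal E$ be the average of $M$ independent samples. Each sample is the $j$th coordinate vector times $\operatorname{sign}z_j$ with probability $|z_j|$, and is zero with the remaining probability. Thus $\mathbb E\hat z=z$.

Define the seminorm $\|z\|_\#=\max_j\|A_zA_j^T\|$. If $|z|$ is $\rho$-spread, then (2) bounds both variances in the matrix Bernstein inequality. A union bound over $j$ shows that, with probability at least $0.9$,
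$$\|\hat z-z\|_\#\le\beta:=C\big(\sqrt{\rho\Lambda/M}+\Lambda/M\big).\tag{13}$$
Partition $X$ by assigning each point to a member of $\mathcal E$ within distance $\beta$ in this seminorm.

Let $x,\bar x$ share a cell, and put $z=(x-\bar x)/2$. Then $\|z\|_\#\le\beta$, and $|z|$ is $\rho$-spread. The matrices $A_zA_j^T$ have norm at most $\beta$. By (6) and (13), some $z'\in\mathcal E$ satisfies
$$\|z'\|_\#\le2\beta,\qquad\|A_zA_{z'}^T-G_z\|\le C\beta\sqrt{\Lambda/M}.$$
Now the matrices $A_jA_{z'}^T$ have norm at most $2\beta$. By (6) again, some $z''\in\mathcal E$ satisfies
$$\|A_{z''}A_{z'}^T-A_zA_{z'}^T\|\le C\beta\sqrt{\Lambda/M}.$$
Since $M\ge q^{160}$,
$$C\beta\sqrt{\Lambda/M}\le\frac{C\Lambda q^{40}}{b}\big(q^{-100}+\sqrt\Lambda\,q^{-80}\big)\le q^{-35}/b.$$
So all the matrices $G_{x-\bar x}=4G_z$ are covered by $|\mathcal E|^2$ balls of radius $\varepsilon/2$. Choose one such matrix from each ball that contains any. This gives $\mathcal S$ and property 1.

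Finally, fix $x_0$ in each cell, and subdivide the cell according to a nearest member $G_{z_0}\in\mathcal S$ to $G_{x-x_0}$. Property 2 follows from $G_x\preceq2G_{x_0}+2G_{x-x_0}$. There are at most $|\mathcal E|^3\le\exp(bq^{-38})$ cells. ∎

The next lemma is the matrix multiplicative weights argument, as used for online learning of quantum states in [ACHKN].

**Lemma 8.** Let $\mathcal F$ be a finite set of symmetric $m\times m$ matrices of norm at most one, and let $0<\zeta\le1$. The unit ball of $\mathbb R^m$ can be partitioned into at most
$$(2|\mathcal F|+1)^{16\zeta^{-2}\log(m+1)}$$
classes, on each of which every form $y^TFy$, $F\in\mathcal F$, varies by at most $\zeta$.

*Proof.* Extend $y$ to a unit vector in $\mathbb R^{m+1}$, and pad the matrices with zeros. Start with $H=0$. While some $F\in\mathcal F\cup(-\mathcal F)$ satisfies
$$y^TFy>\frac{\operatorname{tr}(e^HF)}{\operatorname{tr}e^H}+\frac\zeta2,$$
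replace $H$ by $H+\zeta F/4$.

The quantity $\log\operatorname{tr}e^H-y^THy$ is nonnegative and starts at $\log(m+1)$. By the Golden–Thompson inequality and $e^a\le1+a+a^2$ for $|a|\le1$, each step decreases it by at least $\zeta^2/16$. Classify $y$ by its sequence of updates. In each class, the stopping rule puts $y^TFy$ within $\zeta/2$ of a common value. ∎

**Lemma 9 (many scales at once).** Let $P$ be an orthogonal projection of rank at most $bq^4$. Let $X,X'\subset T$ be finite. Suppose that every $x\in X$ is $\rho$-spread and satisfies $\|PA_x\|^2\le1/b$ and $\|PA_x\|_F\le f$. With probability at least $1-\exp(-bq^{-10})$, all $x\in X$ and $x'\in X'$ satisfy
$$|\langle PA_{x'}g',A_xg\rangle|\le C\Big(\|PA_{x'}g'\|\,\omega(X)+f\,\omega(X')+\frac{R+1}{q}\Big).$$

*Proof.* Put $\alpha=b^{-1/2}$, and partition $X$ by Lemma 7.

**Step 1: discretization.** Maurey's method with $C\Lambda bq^6$ samples, together with (6), shows that each cell contains an $\alpha q^{-3}$-net $\mathcal N$ for the distance $\|A_x-A_{\bar x}\|$, with $\log|\mathcal N|\le bq^{10}$.

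Apply Lemma 5 with $u^2=b$ to $\{z\in X-X:\|A_z\|\le\alpha q^{-3}\}$. Outside probability $e^{-b}$, all these $z$ satisfy
$$\|PA_zg\|\le4\omega(X)+C/q.$$
It therefore suffices to treat $x$ in the nets.

**Step 2: a covariance bound for each cell.** For each cell put $\Sigma=P(2G_{x_0}+2G_{z_0}+2\varepsilon I)P$. Then
$$PG_xP\preceq\Sigma\text{ on the cell},\qquad\|\Sigma\|\le12\alpha^2,\qquad\operatorname{tr}\Sigma\le10f^2+2q^{-26}.$$
Apply Gaussian concentration, with a union bound over cells and $j$. Outside probability $\exp(-bq^{-9})$, every cell satisfies
$$\max_j\|\Sigma^{1/2}A_jg'\|\le C(f+q^{-4}).\tag{14}$$
Fix such a $g'$, and write $R'=R_0(g')$. We may assume $R'>0$.

**Step 3: a common metric.** The vectors $y=PA_{x'}g'$ have norm at most $R'$. Apply Lemma 8 to the vectors $y/R'$, with
$$\zeta=q^{-12},\qquad\mathcal F=\{I\}\cup\{PSP/(4\alpha^2):S\in\mathcal S\}.$$
There are at most $\exp(bq^{-12})$ classes. Fix a class $Y$ and a point $y_0\in Y$. For $y\in Y$ and $x,\bar x$ in a common cell, Lemmas 7 and 8 give
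$$\|y_0\|\le\|y\|+R'q^{-6},\qquad\|A_{x-\bar x}^Ty\|^2\le\|A_{x-\bar x}^Ty_0\|^2+6\alpha^2q^{-12}R'^2.\tag{15}$$

**Step 4: comparison.** Fix a cell with net $\mathcal N$, and a class $Y$. For $(x,y),(\bar x,\bar y)\in\mathcal N\times Y$, write $A_x^Ty-A_{\bar x}^T\bar y=A_x^T(y-\bar y)+A_{x-\bar x}^T\bar y$. This gives
$$\|A_x^Ty-A_{\bar x}^T\bar y\|^2\le2\|\Sigma^{1/2}(y-\bar y)\|^2+2\|A_{x-\bar x}^Ty_0\|^2+12\alpha^2q^{-12}R'^2\,\mathbf 1_{x\ne\bar x}.$$
The right side is the variance of the increment of the process
$$\sqrt2\,\langle\Sigma^{1/2}y,g''\rangle+\sqrt2\,\langle y_0,A_xg\rangle+\sqrt6\,\alpha q^{-6}R'\gamma_x,$$
where $g''$ and $(\gamma_x)_{x\in\mathcal N}$ are new independent standard Gaussian vectors.

Apply the Sudakov–Fernique inequality. The first summand equals $\sqrt2\sum_jx'_j\langle\Sigma^{1/2}A_jg',g''\rangle$, so it is controlled by (14). The last is controlled by $\log|\mathcal N|\le bq^{10}$. We obtain
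$$\mathbb E_g\sup_{\mathcal N\times Y}\langle y,A_xg\rangle\le C\big((f+q^{-4})\,\omega(X')+\|y_0\|\,\omega(X)+R'/q\big).$$

This supremum is $\alpha R'$-Lipschitz in $g$. There are at most $\exp(2bq^{-12})$ pairs of a cell and a class. Outside probability $\exp(-bq^{-9})$, all these suprema, for both $g$ and $-g$, exceed their means by at most $CR'q^{-4}$. The first inequality in (15), and $\omega(X),\omega(X')\le q$, now give the stated bound. The three failure probabilities sum to less than $\exp(-bq^{-10})$. ∎

## 6. Proof of Proposition 4(b)

### A greedy decomposition

For $x\in T_0$, start with $U_0=\emptyset$. For $1\le k\le K$, obtain $U_k$ from $U_{k-1}$ by repeatedly adding a set $W\in\mathcal W$ whose uncovered part has $x$-mass greater than $4^{-k}$, until none remains. Put $U_k=U_K$ for $k>K$.

Step $k$ adds at most $4^k\|x^k\|_1$ sets. This has three consequences.

- The set $U_k$ is a union of at most $4^k$ members of $\mathcal W$. It has size at most $4^kst$, and takes at most $\exp(2\cdot4^k\Lambda)$ values.
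- Given the earlier sets, $U_k$ has cost $c_k\le C\Lambda(1+4^k\|x^k\|_1)$. Hence $\sum_k4^{-k}c_k\le C\Lambda$.
- By (H), $x|_{U_k^c}$ is $4^{-k}$-spread for $0\le k\le K$. By (3), $\|A_{x^k}\|\le2^{1-k}\|x^k\|_1^{1/2}$.

For $h\ge0$, put
$$k_h=200\cdot2^h\lceil\log_4t\rceil,\qquad q_h=4^{k_h/200},\qquad V_h=U_{k_h},$$
and put $V_{-1}=\emptyset$. Then $q_0\ge t$ and $q_{h+1}=q_h^2$. Let $H$ be the least $h$ with $k_h\ge K$. Since $\log m\le t$, we have $H\le C\log t$.

Write $x^{[h]}=x|_{V_{h+1}\setminus V_h}$ and $x^\infty=x|_{U_K^c}$. Then
$$\begin{aligned}Q(x,x)={}&Q(x|_{V_0},x|_{V_0})+Q(x,x^\infty)+Q(x^\infty,x|_{V_H})\\&+\sum_{0\le h<H}\big[Q(x|_{V_{h+1}},x^{[h]})+Q(x^{[h]},x|_{V_h})\big].\end{aligned}\tag{16}$$

Apply Proposition 6 to the sets $U_{\min(k,k_0)}$, with $D=C\log t$ and $\Gamma=C\Lambda$. It bounds the first term by $C(R+\sqrt t)\sqrt L$, with probability at least $0.99$.

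By (3), $\|A_{x^\infty}\|\le1/m$. Lemma 5 with $P=I$, together with (7), bounds the next two terms by $CR\sqrt\Lambda$, again with probability at least $0.99$.

It remains to bound the sum. Fix $h<H$, and write $q=q_h$ and $z=x^{[h]}$. This vector is $q^{-200}$-spread. Let $z'$ be $x|_{V_{h+1}}$ or $x|_{V_h}$. By symmetry between $g$ and $g'$, it suffices to estimate $Q(z',z)$. Put
$$w_h=x(V_{h+1}\setminus V_{h-1}),\qquad\text{so that }\sum_hw_h\le2.$$

### Spectral projections

Put $b_i=q^{200+2i}$, and let $J$ be the least $i\ge0$ with $b_i\ge m$. Since $k_h<K$,
$$(J+1)\log q\le C\log m.\tag{17}$$

For $i<J$, apply Lemma 7 with $b=b_i$ to $\{x^{[h]}:x\in T_0\}$. The cell of $z$ supplies a matrix $2G_{x_0}+2G_{z_0}$ of trace at most $10t$. Let $E_i$ be the span of its eigenvectors with eigenvalue greater than $1/(2b_{i+1})$. Then $\dim E_i\le20tb_{i+1}$. By property 2 of that lemma, $\|A_z^Tv\|^2\le1/b_{i+1}$ for unit vectors $v\perp E_i$.

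Put $E_J=\mathbb R^m$. Let $P_i$ project onto the orthogonal complement of $E_0+\dots+E_{i-1}$ in $E_0+\dots+E_i$. These projections are mutually orthogonal, and
$$\sum_{i=0}^JP_i=I,\qquad\operatorname{rank}P_i\le b_iq^4,\qquad\|P_iA_z\|^2\le1/b_i.$$
For $i=0$, the last inequality follows from (3). As $x$ varies, $P_i$ takes at most $\exp(2b_iq^{-38})$ values.

### Applying Lemma 9

For each $i$, group the points $x\in T_0$ according to the following data:

- the projection $P_i$;
- the numbers $\|P_iA_z\|_F$ and $w_h$, rounded up to multiples $f$ and $w$ of $q^{-3}$;
- the set $V_{h-1}$ if $i<150$, or the set $V_{h+1}$ if $i\ge150$.

The sets $V_{h-1}$ and $V_{h+1}$ take at most $\exp(q^{101})$ and $\exp(q^{401})$ values, respectively. So there are at most $\exp(b_iq^{-30})$ groups.

Within a group, let $X$ and $X'$ be the sets of the vectors $z$ and $z'$. Since $|V_{h+1}|\le sq^{401}$, estimates (7) and (8) give
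$$\begin{array}{lll}i<150:&\omega(X)\le Cw\sqrt\Lambda,&\omega(X')\le C(\sqrt{\log q}+w\sqrt\Lambda);\\[3pt] i\ge150:&\omega(X)\le C(w\sqrt{\log q}+q^{-401}),&\omega(X')\le C\sqrt{\log q}.\end{array}$$
In the first line, we split $z'$ into its parts inside and outside $V_{h-1}$.

Apply Lemma 9 to every group, for every $h$ and $i$, and for both kinds of terms in the sum in (16). The total failure probability is at most
$$2\sum_{h,i\ge0}\exp\big(q_h^{170+2i}-q_h^{190+2i}\big)<0.01.$$
Put $\chi_i=\sqrt\Lambda\,\mathbf 1_{i<150}$. On the remaining event, for all $x\in T_0$,
$$\begin{aligned}|\langle P_iA_{z'}g',A_zg\rangle|\le C\Big[&w_h\|P_iA_{z'}g'\|(\sqrt{\log q}+\chi_i)\\&+\|P_iA_z\|_F(\sqrt{\log q}+w_h\chi_i)+\frac{R+\sqrt t}{q}\Big].\end{aligned}$$
The last term absorbs the rounding errors.

Sum over $i$, using orthogonality, Cauchy–Schwarz and (17):
$$|Q(z',z)|\le C\Big[w_h(R+\sqrt t)\sqrt\Lambda+\|A_{x^{[h]}}\|_F\sqrt{\log m}+(R+\sqrt t)\frac{\log m}{q_h}\Big].$$
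Finally, sum over $h$. We have $\sum_hw_h\le2$ and $\sum_h(\log m)/q_h\le2$. The vectors $x^{[h]}$ have disjoint supports, so (1) gives
$$\sum_{h<H}\|A_{x^{[h]}}\|_F\le\sqrt{Ht}\le C\sqrt{t\log t}.$$
The sum in (16) is therefore at most
$$C(R+\sqrt t)\sqrt\Lambda+C\sqrt{t\log m\log t}\le C(R+\sqrt t)\sqrt L$$
in absolute value. This proves Proposition 4(b), and hence Theorem 1. ∎

## 7. Proof of Theorem 2

We construct a sparse vector that resonates with several large Fourier coefficients of $\xi$ at once. It is supported on a Bohr-type set, as in standard examples of sets with many large Fourier coefficients.

We may assume that $m$ is large. Write $e(a)=\exp(2\pi\mathrm ia/m)$ and
$$\hat\xi_k=m^{-1/2}\sum_{a=0}^{m-1}\xi_a\,e(-ka).$$

**Large coefficients.** For $1\le k<m/2$, the coefficient vectors of $\operatorname{Re}\hat\xi_k$ are orthogonal, have norm $1/\sqrt2$, and have entries bounded by $m^{-1/2}$.

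We use Sudakov minoration and its Bernoulli version [Ta]. For $N$ vectors at mutual distance at least one, with entries bounded by $\epsilon$, the expected maximum of the associated sums is at least $c\min(\sqrt{\log N},1/\epsilon)$. Thus, over any set of at least $\sqrt m$ of these frequencies, $\max_k\operatorname{Re}\hat\xi_k$ has mean at least $2c_1\sqrt{\log m}$, for an absolute $c_1>0$.

This maximum is convex and $1$-Lipschitz in $\xi$. By concentration, it is at least $c_1\sqrt{\log m}$ outside probability $Cm^{-c}$. Apply this to $\lceil\log m\rceil$ disjoint sets of frequencies. After adjusting constants, with probability at least $1-Cm^{-c}$ there are at least $\log m$ frequencies with
$$|\hat\xi_k|\ge c_1\sqrt{\log m}.\tag{18}$$

**Nearby columns.** The vectors $u_k=m^{-1/2}(e(ki))_{0\le i<m}$ are orthonormal. For $0\le j<m$, the $j$th column of $\Phi$ satisfies
$$u_k^*\Phi_j=m^{-1/2}e(-kj)(\hat\xi_k+\epsilon_{jk}),\qquad\epsilon_{jk}=m^{-1/2}\Big(\sum_{a=-j}^{-1}-\sum_{a=m-j}^{m-1}\Big)\xi_a\,e(-ka).$$
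Each of the two sums has $j$ independent terms. Choose a small absolute $\beta>0$. Subgaussian tails and a union bound show that, outside probability $C/m$,
$$|\epsilon_{jk}|\le C\sqrt{\beta\log m}\le\tfrac13c_1\sqrt{\log m}\qquad\text{for all }0\le j<\beta m\text{ and all }k.$$

**The sparse vector.** On these events, put
$$r=\lfloor\log_6\log m\rfloor,\qquad s_0=\Big\lceil\frac{C_1m}{\log m\log\log m}\Big\rceil,$$
and choose $r$ frequencies satisfying (18). Divide the unit circle into six equal arcs. For large $m$ we have $6^rs_0\le\beta m$. By the pigeonhole principle, there is a set $S$ of $s_0$ integers in $[0,\beta m)$ such that, for each chosen $k$, the points $e(-kj)$, $j\in S$, lie in one arc. Hence $|\sum_{j\in S}e(-kj)|\ge s_0\sqrt3/2$.

Let $v=\mathbf 1_S/\sqrt{s_0}$. For each chosen $k$,
$$|u_k^*\Phi v|\ge\Big(\frac{\sqrt3}2-\frac13\Big)c_1\sqrt{\frac{s_0\log m}{m}}\ge\frac{c_1}2\sqrt{\frac{s_0\log m}{m}}.$$
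Bessel's inequality gives
$$\|\Phi v\|^2\ge\frac{c_1^2\,r\,s_0\log m}{4m}>2$$
when $C_1$ is large enough. Thus $\delta_s>1$ for every $s\ge s_0$. ∎
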